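\documentclass[a4paper,reqno]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\setlist[enumerate]{leftmargin=*,topsep=2pt,itemsep=2pt}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\Cnt}{Cnt}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\mbV}{\mathbb V}
\newcommand{\mbW}{\mathbb W}
\newcommand{\mbL}{\mathbb L}
\newcommand{\mcO}{\mathcal O}
\newcommand{\mcN}{\mathcal N}
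\newcommand{\mcZ}{\mathcal Z}
\newcommand{\mcF}{\mathcal F}
\newcommand{\mcK}{\mathcal K}
\newcommand{\mcC}{\mathcal C}
\newcommand{\E}{\overline{\mathcal E}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\red}{\mathrm{red}}

\begin{document}
\title{Arithmetic Transfer at Ramified Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Identities between intersection numbers on Rapoport--Zink spaces and derivatives of orbital integrals are the local input to W. Zhang's approach to the arithmetic Gan--Gross--Prasad conjecture. This article proves such identities, in every dimension, for a \emph{ramified} quadratic extension $F/F_0$ of $p$-adic fields with $p$ odd. They were conjectured by Rapoport, Smithling and Zhang \cite{RSZ1,RSZ2}.

For unramified $F/F_0$, the basic identity is the Arithmetic Fundamental Lemma (AFL). It was proved by global methods in \cite{Z,MZ,ZZ}, with Mihatsch's local constancy theorem \cite{M} extending it to all regular semi-simple elements. The ramified conjectures, which \cite{M} names as another setting for that theorem, were known in dimensions $2$ and $3$ by direct calculation; see \cite{LRZ} for a recent account. Ramified primes cannot be avoided when the totally real base field is $\mathbb Q$, and the main application in \cite{DZ}, for instance, assumes that there are none. We first state our result in the notation of \cite{RSZ2}, which is recalled in Section \ref{sectAT}.

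\begin{thm}\label{thmAT}
Let $F/F_0$ be ramified and $n\geq2$. Let $f_0$ be the test function on $U(W_0)$ attached to the exotic smooth spaces $\mcN_{n-1}$ and $\mcN_n$. There is a function $f\in C_c^\infty(S_n)$ with transfer $(f_0,0)$ such that
$$2\,\omega(\gamma)\,\partial\!\Orb(\gamma,f)=-\Int(g)\cdot\log q$$
for every regular semi-simple $\gamma\in S_n$ that matches an element $g\in U(W_1)$.
\end{thm}

This is \cite[Conjecture 1.1 (a)]{RSZ1} for odd $n$ and \cite[Conjecture 1.5 (b)]{RSZ2} for even $n$. These conjectures have a second part: \emph{every} $f$ with this transfer should satisfy the identity up to an orbital integral. That part follows from Theorem \ref{thmAT} and the density conjecture \cite[Conjecture 5.16, Lemma 5.18]{RSZ1}, a statement in harmonic analysis which we do not address.

We deduce Theorem \ref{thmAT} from a ramified AFL with an explicit test function. Let $\pi\in F$ be a uniformizer with $\bar\pi=-\pi$, put $\varpi=\pi^2$, and let $k$ be the residue field and $q=|k|$. Let $\eta$ be the quadratic character of $F/F_0$ and $\tilde\eta$ an extension to $F^\times$ that is trivial on $1+\pi\mcO_F$. We extend the normalized absolute value of $F_0$ to $F$. Let $S_n=\{\gamma\in\GL_n(F)\mid\gamma\bar\gamma=1\}$. Assume that $n=2m$ and put $M_0=\mcO_F^m\oplus\pi^{-1}\mcO_F^m$. For $\gamma\in S_n$ with lower left $m\times m$ block $c$, a column vector $v$ and a row vector $v^*$ over $F_0$, define
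$$f'(\gamma,v,v^*)=\tilde\eta\big((-1)^{m(m-1)/2}\det c\big)^{-1}$$
if $\gamma M_0=M_0$, $\pi c\in\GL_m(\mcO_F)$ and $v,v^*$ are integral. Set $f'=0$ otherwise. With $\Omega=\Omega(\gamma,v)=\det(v,\gamma v,\dots,\gamma^{n-1}v)$, put
$$\Orb(\gamma,v,v^*;s)=\tilde\eta(\Omega)\,|\pi^m\Omega|^{-s}\int_{\GL_n(F_0)}f'(h^{-1}\gamma h,h^{-1}v,v^*h)\,\eta(\det h)\,|\det h|^s\,dh,$$
where the stabilizer of $M_0$ has volume $1$.

We call a lattice in a hermitian space \emph{self-dual} if it is self-dual for $\tr_{F/F_0}(\ ,\ )$. For a unitary operator $g$ and a vector $u$, let $\Cnt(g,u)$ be the number of $g$-stable self-dual lattices that contain $u$. It is zero if the space is non-split. In that case the space is the space $\mbV$ of special homomorphisms for the $\pi$-modular Rapoport--Zink space $\mcN=\mcN_n$. With $\Delta\subset\mcN\times\mcN$ the diagonal and $\mcZ(u)$ the Kudla--Rapoport divisor, we put
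$$\Int(g,u)=\chi\big(\mcO_\Delta\otimes^{\mbL}\mcO_{(\mathrm{id}\times g)\Delta}\otimes^{\mbL}\mcO_{\mcZ(u)\times\mcN}\big).$$

\begin{thm}\label{thmAFL}
Let $n$ be even and let $(\gamma,v,v^*)$ be regular semi-simple with match $(g,u)$.
\begin{enumerate}[label=(\arabic*)]
\item We have $\Orb(\gamma,v,v^*;0)=\Cnt(g,u)$.
\item If $(g,u)\in U(\mbV)\times\mbV$, then $2\frac{d}{ds}\big|_{s=0}\Orb(\gamma,v,v^*;s)=-\Int(g,u)\cdot\log q$.
\end{enumerate}
\end{thm}

The proof is local and uses no induction on $n$. In Section 2 we describe regular semi-simple orbits by pairs $(P,Q)$ of coprime polynomials. We show that a function $D(P,Q)$ is zero if it has three properties:
\begin{enumerate}[label=(D\arabic*)]
\item $D(P,Q)=0$ unless $P$ and $Q$ are integral and have a common factor modulo $\pi$.
\item $D$ is invariant under the \emph{shifts} of Lemma \ref{lemShift}, which add a multiple of $Q$ to $P$.
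\item For separable $P$, the function $D(P,\cdot)$ is locally constant, square-integrable and fixed by the Weyl element $w$ in the Weil representation.
\end{enumerate}
Section 3 applies this to orbital integrals. It proves Theorem \ref{thmAFL} (1) and computes how far the derivative is from satisfying (D3).

The main geometric step is in Section 4. At every point $x$ of the generic fiber of $\mcN$, we compute the Fourier transform in $u$ of the multiplicity of $\mcZ(u)$ at $x$. The answer is a kernel defined on the Fargues--Fontaine curve (Theorem \ref{thmMod}). It plays the role that the modularity of arithmetic theta series has in \cite{Z}. Section 5 evaluates it on fixed loci and proves Theorem \ref{thmAFL} (2). Section 6 deduces Theorem \ref{thmAT}.

In \cite{RSZ1,RSZ2}, it is assumed that $F_0=\mathbb Q_p$ whenever formal schemes occur. For other $F_0$, the moduli spaces, duals and crystals are understood relative to $\mcO_{F_0}$, as in \cite{LL,Y,LRZ}, and we use the foundational facts quoted in Sections 4--6 in their relative form. Nothing else depends on $F_0$.

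\subsection*{Acknowledgment of sources}
The semi-Lie algebra formulation, the use of the Weil representation and derived fixed loci, and the method of passing between $n$ and $n+1$ come from \cite{Z}. The uncertainty argument in Lemma \ref{lemUnc} follows Beuzart-Plessis \cite{BP}. The shifts are a version of automorphisms used in \cite{AGRS}. Fourier invariance along vertical curves was found by Li--Zhang \cite{LZ} and used for our space by Li--Liu \cite{LL}. Computing multiplicities at infinite level is an idea of Q. Li \cite{Li}.

\section{Invariants and the Weil representation}
In this section we prove the vanishing criterion. Until Section \ref{sectAT}, $n=2m$ is even. We fix a character $\psi$ of $F_0$ with conductor $\mcO_{F_0}$ and put $\psi_F=\psi\circ\tr$. Hermitian forms are linear in the first variable, and $\hat\phi(u)=\int\phi(u')\psi_F((u,u'))\,du'$ for the self-dual measure. Thus $\hat1_\Lambda=1_\Lambda$ for self-dual $\Lambda$. Such lattices exist only in split spaces of even dimension, and $\pi(\ ,\ )$ induces a symplectic form on $\Lambda/\pi\Lambda$.

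Attach to $(g,u)$, resp.\ $(\gamma,v,v^*)$, the characteristic polynomial $P$ and the linear form
$$\mu\colon B=F[T]/(P)\to F,\qquad \mu(b)=(b(g)u,u),\quad\text{resp.}\quad\mu(b)=v^*b(\gamma)v.$$
Let $t$ be the class of $T$. The algebra $B$ has a conjugate-linear involution with $\bar t=t^{-1}$, whose fixed algebra we call $A$. The element is \emph{regular semi-simple} if the hermitian form $\mu(a\bar b)$ on $B$ is non-degenerate. We then call $(P,\mu)$ its \emph{invariant}, and say that it is split or non-split according to this form. Invariants classify the regular semi-simple orbits on both sides, and matching means equality of invariants, cf.\ \cite[\S2]{Z}.

We encode $\mu$ by the polynomial $Q$ of degree $<n$ with
$$Q/P=\pi\,\mu\big(t/(T-t)\big).$$
Non-degeneracy means that $P$ and $Q$ are coprime. The invariant is \emph{integral} if $P,Q\in\mcO_F[T]$. Note that $\pi\mu(tb)$ is the coefficient of $t^{n-1}$ in $Q(t)b$. So if $P$ is integral and $R_1$ is a direct factor of $R=\mcO_F[t]$, then
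\begin{equation}\label{eqDual}
Q(t)\in\pi^jR_1\iff\mu(R_1)\subseteq\pi^{j-1}\mcO_F.
\end{equation}
For the same reason, $R$ is self-dual if and only if $Q(t)\in R^\times$.

\begin{lem}\label{lemShift}
Let $(g,u)$ have integral invariant $(P,Q)$ and let $\lambda\in\mcO_{F_0}$. Put $d=1+\lambda\pi\mu(1)/2$, $\lambda'=\lambda/\bar d$ and $r=1+\lambda'\pi(\,\cdot\,,u)u$. Then $r$ is unitary and $(gr,u)$ has invariant
$$(P_\lambda,Q_\lambda)=\big(P-\lambda'Q,\ (d/\bar d)Q\big).$$
We call this the shift by $\lambda$. The polynomial $P_\lambda$ is separable for all but finitely many $\lambda$.
\end{lem}
\begin{proof}
Unitarity is the identity $c+\bar c+c\bar c\mu(1)=0$ for $c=\lambda'\pi$. We have $gr=g+c(\,\cdot\,,u)gu$ and $ru=(d/\bar d)u$. The formulas for the determinant and the inverse of a rank one perturbation now give $P_\lambda$ and $Q_\lambda$. Finally, $P/Q$ has only finitely many critical values.
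\end{proof}

Let $P$ be separable. Then $\mu=\tr_{B/F}(\xi\,\cdot)$ for a unique $\xi\in A^\times$, and we use $\xi$ in place of $Q$. Write $A=\prod A_i$ as a product of fields, $B_i=A_i\otimes F$ and $\eta_i=\eta\circ\Nm_{A_i/F_0}$. The group $\SL_2(A)$ acts unitarily on $L^2(A)$, through the Kirillov models of the principal series attached to the pairs $(1,\eta_i)$. The upper unipotent element $n(b)$ acts as multiplication by $\psi(\tr b\xi)=\psi(\mu(b))$. We use the following facts about $w=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, see \cite[\S1, \S3 and Theorem 4.6]{JL}.
\begin{enumerate}[label=(W\arabic*)]
\item For $\Phi\in C_c^\infty(A\times A)$, put
$$I_s(\Phi)(\xi)=\int_{A^\times}\Phi(a,\xi/a)\,\eta(\Nm a)\,|\Nm(a^2/\xi)|^{-s/2}\,d^\times a.$$
Then $wI_0(\Phi)=I_0(\hat\Phi)$, where $\hat\Phi$ is taken with respect to $\psi(\tr(xy'+x'y))$.
\item For $\xi_0\in A^\times$, the operator $w$ preserves the functions supported on $\xi_0\Nm(B^\times)$. Pull them back along $\xi(u)=\xi_0u\bar u$ to distributions on the hermitian space $(B,\tr\xi_0a\bar b)$. Then $w$ is the Fourier transform times the Weil index. This index is $1$ if the space is split and $-1$ otherwise. In particular $w^2=1$.
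\item If $\eta_i$ is ramified, then $L^2(A_i)$ has no non-zero $\SL_2(\mcO_{A_i})$-fixed vector. If $\eta_i=1$, the fixed vectors form a line. It is spanned by a function that is positive at every non-zero element of the inverse different.
\end{enumerate}

\begin{lem}\label{lemUnc}
Let $S$ be an order in an \'etale $F_0$-algebra $A$. Let $0\neq f\in L^2(A)$ be locally constant on $A^\times$ and fixed by $w$ and $n(S)$.
\begin{enumerate}[label=(\arabic*)]
\item The function $f$ is fixed by $\SL_2(S)$, and $f(a^2\xi)=\pm f(\xi)$ for $a\in S^\times$. If $S=S_1\times S_2$, then each slice $f(\cdot,\xi_2)$ is square-integrable and fixed by $\SL_2(S_1)$.
\item If $n(b)f=f$, then $b$ is integral.
\end{enumerate}
\end{lem}
\begin{proof}
The group $\SL_2(S)$ is generated by $w$ and $n(S)$, and its diagonal torus gives the relation in (1). So a slice does not change when $\xi_2$ moves in a small open set, which implies the rest of (1).

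The stabilizer of $f$ in $\prod\SL_2(A_i)$ is open. Suppose that $b$ is not integral in $A_i$. The projection of the stabilizer to $\SL_2(A_i)$ then contains an element of non-integral trace $2+b$. It is open and unbounded, hence all of $\SL_2(A_i)$ by \cite{Pr}. So the stabilizer meets $\SL_2(A_i)$ in an open normal subgroup, and therefore contains it. But a function fixed by $n(A_i)$ is zero.
\end{proof}

\begin{thm}\label{thmVan}
A function $D$ on the set of invariants that satisfies (D1), (D2) and (D3) is zero.
\end{thm}
\begin{proof}
Call $(P,Q)$ a counterexample if $D(P,Q)\neq0$, and suppose that one exists. It is integral, and the set $\Sigma$ of common prime factors of $P$ and $Q$ modulo $\pi$ is non-empty. This set is the support of $R^\vee/R$, so it is stable under the involution. Shifts do not change it. Choose $\Sigma$ minimal and fix an orbit $z\subseteq\Sigma$ of the involution. Let $e\geq1$ be the least multiplicity at $z$ of $P\bmod\pi$ among the counterexamples with this $\Sigma$. Call a counterexample \emph{minimal} if it has this $\Sigma$ and this $e$, and $P$ is separable. A general shift by $\lambda\in\varpi\mcO_{F_0}$ shows that minimal ones exist. Below, $\lambda$ is always chosen within its class modulo $\varpi^2$ so that $P_\lambda$ is separable.

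\emph{Step 1: the roots at $z$ are congruent to $\pm1$ modulo $\pi$.} Take any minimal counterexample $(P,\xi)$ and write $R=R_z\times R^z$, $A=A_z\times A^z$, $\xi=(\xi_z,\xi^z)$. By (D1) and \eqref{eqDual}, $D(P,\cdot)$ is fixed by $n(R\cap A)$. So the slice $f=D(P,(\cdot,\xi^z))$ is fixed by $\SL_2(R_z\cap A_z)$. Every point where $f\neq0$ is again a minimal counterexample, because $\Sigma$ is minimal. Its shift by $1$ has multiplicity at least $e$ at $z$, so $Q(t)\in\pi R_z$. By \eqref{eqDual}, $\mu(R_z)\subseteq\mcO_F$. It follows that $n(b)f=f$ for $b=(t-t^{-1})/\pi\in A_z$. By Lemma \ref{lemUnc}, this element is integral. Replacing $t$ by $-t$ if necessary, we conclude that $z=\{T-1\}$ and that
$$X=\frac{t-1}{\pi(t+1)}\in A_z$$
is integral.

\emph{Step 2: the slice is fixed by $\SL_2(S)$ for $S=\mcO_{F_0}[X]$.} Let $P^\flat\in\mcO_{F_0}[x]$ be the characteristic polynomial of $X$, of degree $e$. Define $Q^\flat\in F_0[x]$ by $Q^\flat/P^\flat=\mu_z(1/(x-X))$, where $\mu_z$ is the restriction of $\mu$. Substitute $T=(1+\pi x)/(1-\pi x)$ and work over the ring $\mcO_F\langle x\rangle$ of restricted power series. On the factor at $z$ we have $T-t=2\pi(x-X)/((1-\pi x)(1-\pi X))$. Hence
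\begin{equation}\label{eqFlat}
P=\pi^e\cdot\text{unit}\cdot P^\flat,\qquad Q/P=\tfrac12(1-\varpi x^2)\,Q^\flat/P^\flat+a.
\end{equation}
Here $a\in\mcO_F\langle x\rangle$ is congruent modulo $\pi$ to a constant $a_0\in k$. Since $Q(t)\in\pi R_z$, this constant is also the value at $T=1$ of the reduction of $Q/P$ in $k(T)$. If $\lambda a_0\neq1$ in $k$, the shift by $\lambda$ is therefore minimal. Applying \eqref{eqFlat} to it gives
\begin{equation}\label{eqFlatShift}
P_\lambda^\flat=\text{unit}\cdot\Big((1-\lambda'a)P^\flat-\tfrac12\lambda'(1-\varpi x^2)Q^\flat\Big).
\end{equation}
As $q\geq3$, we can take $\lambda$ to be a unit, and it follows that $Q^\flat$ is integral. Thus $\mu_z(S)\subseteq\mcO_{F_0}$ at every point where $f\neq0$. So $f$ is fixed by $n(S)$, and hence by $\SL_2(S)$.

\emph{Step 3: the contradiction.} Choose a minimal counterexample and a prime factor $\phi$ of $P^\flat\bmod\varpi$ whose multiplicity $e_0\geq1$ is as small as possible. Let $S_\phi$ be the corresponding local factor of $S$ and $f_\phi$ the slice of $f$ through the chosen point. It is fixed by $\SL_2(S_\phi)$. We claim:
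\begin{equation}\label{eqAlt}
\text{wherever $f_\phi\neq0$, the element $Q^\flat(X)$ lies in $S_\phi^\times$ or in $\varpi S_\phi$.}
\end{equation}
Indeed, if it is not in $\varpi S_\phi$, then $\phi$ has multiplicity $<e_0$ in $Q^\flat$. By \eqref{eqFlatShift} with $\lambda$ a unit, it has the same multiplicity in $P^\flat_\lambda$, so this multiplicity is $0$. Lemma \ref{lemUnc} (2) for $b=\varpi^{-1}$ shows that the first case of \eqref{eqAlt} occurs. We pass to such a point.

If $e_0=1$, then $S_\phi$ is an unramified extension of $\mcO_{F_0}$, and (W3) gives a contradiction. Let $e_0\geq2$. Let $\theta$ be a root of a lift of $\phi$, and let $k'$ be the residue field of $\mcO_{F_0}[\theta]$. Let $\beta\in k'$ be the class of $P^\flat(\theta)/\varpi$, and let $\alpha\in k'^\times$ be the coefficient of $(x-\theta)^{e_0}$ in $P^\flat\bmod\varpi$. By \eqref{eqFlat} and \eqref{eqFlatShift}, a shift by $\lambda\equiv\varpi\bmod\varpi^2$ leaves $P^\flat$ and $Q^\flat$ unchanged modulo $\varpi$ and replaces $\beta$ by $\beta-Q^\flat(\theta)/2$. Before such a shift, Lemma \ref{lemUnc} (1) allows us to multiply $Q^\flat(\theta)$ by any square in $k'^\times$. Every element of $k'$ is a sum of two squares. So after at most two shifts we have $\beta=-\alpha$, and \eqref{eqAlt} still applies.

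By the Eisenstein criterion, $S_\phi$ is now a discrete valuation ring with a uniformizer $y=X-\theta$ such that $y^{e_0}\equiv\varpi\bmod\varpi y$. If $e_0$ is odd, the character $\eta\circ\Nm$ of its fraction field is ramified, contradicting (W3). If $e_0$ is even, then $\varpi$ is a square and this character is trivial. By (W3), $f_\phi$ is then non-zero at the point with $Q^\flat(X)=y$. This contradicts \eqref{eqAlt}.
\end{proof}

\section{Orbital integrals and lattices}
We now check the conditions of Theorem \ref{thmVan} on the analytic side. The first step is to write $\Orb$ as a sum over lattices.

Let $\sigma$ be the conjugation on $F^n$, so that $\sigma\gamma\sigma=\gamma^{-1}$. For a $\sigma$-stable lattice $M$, write $\overline M=M/\pi M$ and let $\overline M^+$ be its $\sigma$-fixed part. Call $M$ \emph{admissible} if it is stable under $\sigma$ and $\gamma$ and $\overline M=\overline M^+\oplus\gamma\overline M^+$. In that case, choose $\sigma$-fixed $x_1,\dots,x_m\in M$ that lift a basis of $\overline M^+$ and put
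$$\Omega_M=\frac{v\wedge\gamma v\wedge\dots\wedge\gamma^{n-1}v}{x_1\wedge\gamma x_1\wedge\dots\wedge x_m\wedge\gamma x_m}.$$
This is well defined up to units that are squares modulo $\pi$. The $\sigma$-stable lattices with $\dim\overline M^+=m$ form the orbit $\GL_n(F_0)M_0$. The definition of $f'$ therefore unfolds to
\begin{equation}\label{eqLat}
\Orb(\gamma,v,v^*;s)=\sum_M\tilde\eta(\Omega_M)\,|\Omega_M|^{-s},
\end{equation}
where $M$ runs over the admissible lattices with $v\in M$ and $v^*(M)\subseteq\pi^{-1}\mcO_F$. The right hand side makes sense for any conjugate-linear involution $\sigma$ that inverts $\gamma$ and fixes $v$ and $v^*$. It depends only on the invariant, and we abbreviate it to $\Orb(s)$.

\begin{lem}\label{lemOrb}
The function $\Orb(s)$ vanishes on non-integral invariants, equals $1$ on integral invariants with $Q(t)\in R^\times$, and is invariant under shifts. The same holds for $\Cnt$.
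\end{lem}
\begin{proof}
In both sums, the lattices lie between $R$ and its dual, after identifying the space with $B$. This gives the first claim. If $Q(t)\in R^\times$, the only candidate is $R$, so $\Cnt=1$. Since $t$ preserves a symplectic form on $\overline R$, we have $\det t\equiv1$. So $P\bmod\pi$ is $T^m$ times a polynomial in $T+T^{-1}$. Then $\overline R^+=k[y]$ for $y=t+t^{-1}$, and $\overline R$ is free over it with basis $1,t$. Thus $R$ is admissible. Taking $x_j=y^{j-1}$ gives $\Omega_R=(\det t)^{m-1}\equiv1$.

The element $r$ of Lemma \ref{lemShift} preserves every self-dual lattice that contains $u$, so $\Cnt$ is invariant under shifts. On the other side, put $J=1+\frac12\lambda\pi vv^*$ and $\gamma'=J\gamma\bar J^{-1}\in S_n$. As $\bar J^{-1}J=1+\lambda'\pi vv^*$, the triple $(\gamma',v,v^*)$ has the shifted invariant. A triangular change of basis gives $\Omega(\gamma',v)=\bar d^{\,1-n}\Omega(\gamma,v)$, and $\bar d\equiv1\bmod\pi$. If $M$ is $\sigma$-stable with $v\in M$ and $v^*(M)\subseteq\pi^{-1}\mcO_F$, then $J$ and $\bar J$ preserve $M$. They act trivially on $\overline M^+$ and on $\overline M/\overline M^+$. So \eqref{eqLat} has the same terms for $\gamma$ and $\gamma'$.
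\end{proof}

Let $P$ be separable, and let $|\cdot|_i$ be the normalized absolute value of $A_i$. Define $\mcK=\sum_i\mcK_i$ on $L^2(A)$ by
$$\mcK_if(\xi)=\int_{a\in A_i^\times,\ \eta_i(a)=-1}f(a\xi)\,\frac{|a|_i}{|1-a|_i}\,d^\times a.$$
Here $a$ acts on the $i$-th component only, and the volume of $\mcO_{A_i}^\times$ is the residue degree of $A_i/F_0$. Let $I'$ denote the derivative of $I_s$ at $s=0$.

\begin{lem}\label{lemDer}
If $\hat\Phi=\Phi$, then $wI'(\Phi)=I'(\Phi)+\log q\cdot\mcK I_0(\Phi)$.
\end{lem}
\begin{proof}
We show that $I'(\hat\Phi)=w\big(I'(\Phi)+\log q\cdot\mcK I_0(\Phi)\big)$ for all $\Phi$. By the Leibniz rule we may assume that $A=A_i$ is a field, with residue cardinality $q_i$. For unitary $\chi$, put $Mf(\chi)=\int f(\xi)\chi(\xi)|\xi|_i^{1/2}d^\times\xi$. Tate's functional equation in both variables gives
$$MI_s(\hat\Phi)(\chi^{-1}\eta_i)=\gamma\big(\tfrac{1+s}2,\chi\big)\,\gamma\big(\tfrac{1-s}2,\chi\eta_i\big)\,MI_s(\Phi)(\chi).$$
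Let $\mathfrak a(\chi)$ be the conductor exponent. Differentiating the $L$- and $\varepsilon$-factors gives
$$\frac{\gamma'}{\gamma}\big(\tfrac12,\chi\big)=\text{const}-\mathfrak a(\chi)\log q_i+\log q\int_{|a|_i\neq1}\chi(a)\frac{|a|_i^{1/2}}{|1-a|_i}\,d^\times a.$$
Since $\eta_i$ is tame, $\mathfrak a(\chi\eta_i)-\mathfrak a(\chi)$ is the mean of $\chi(1-\eta_i)$ over the units, and $|1-a|_i=1$ for units with $\eta_i(a)=-1$. So the logarithmic derivative at $s=0$ of the product of the two $\gamma$-factors is
$$\log q\int_{\eta_i(a)=-1}\chi(a)\frac{|a|_i^{1/2}}{|1-a|_i}\,d^\times a.$$
This is the Mellin multiplier of $\log q\cdot\mcK$.
\end{proof}

\begin{prop}\label{propAn}
We have $\Orb(0)=\Cnt$. For separable $P$, the restriction of $\Orb'(0)$ to the non-split $\xi$ is locally constant and square-integrable, and on these $\xi$
$$(w-1)\Orb'(0)=\log q\cdot\mcK\Cnt.$$
\end{prop}
\begin{proof}
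Fix $\gamma$ with separable $P$. Identify $F_0^n$ and its dual with $A$, so that $(v,v^*)=(1,\xi)$. There are finitely many $A^\times$-orbits of admissible lattices, by the Jordan--Zassenhaus theorem. The conditions on $M$ in \eqref{eqLat} say that $v$ lies in $M\cap A$ and $v^*$ in its trace dual. The characteristic function $\Phi_M$ of the product of these two lattices satisfies $\hat\Phi_M=\Phi_M$. Since $\Omega_{a^{-1}M}=\Nm(a)\Omega_M$, we obtain a finite sum
\begin{equation}\label{eqSum}
|\Nm\xi|^{s/2}\Orb(s)=\sum_Mc_M(s)\,I_s(\Phi_M)(\xi)
\end{equation}
with entire coefficients $c_M$. So $\Orb(0)$ satisfies (D3), by (W1).

The function $\Cnt(g,\cdot)$ is the sum of the $1_\Lambda$ over finitely many orbits of self-dual lattices under the centralizer of $g$. It has bounded support in $\xi$ and grows at most like $\prod_i(1+\big|\log|\xi_i|_i\big|)$. So it satisfies (D3), by (W2). Lemma \ref{lemOrb} and Theorem \ref{thmVan} now give $\Orb(0)=\Cnt$.

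In particular $\Orb(0)$ vanishes at non-split $\xi$, so the factor $|\Nm\xi|^{s/2}$ does not affect the derivative there. The last claim follows by differentiating \eqref{eqSum} and applying Lemma \ref{lemDer}.
\end{proof}

\section{Special divisors and their Fourier transforms}
The aim of this section is Theorem \ref{thmMod}. Let $\breve F$ be the completion of a maximal unramified extension of $F$. The formal scheme $\mcN$ over $\mcO_{\breve F}$ parametrizes formal $\mcO_{F_0}$-modules $X$ with an $\mcO_F$-action of signature $(1,n-1)$, a polarization $\lambda_X$ with kernel $X[\pi]$ and a framing, subject to the wedge and spin conditions \cite[\S6]{RSZ2}. Let $\E$ be the Lubin--Tate group of $F$ with the conjugate $\mcO_F$-action. The space $\mbV$ consists of the $F$-linear quasi-homomorphisms from the special fiber of $\E$ to the framing object. We give it the form $(u,u')=u'^*u$, where $u^*=-\varpi^{-1}\lambda_{\E}^{-1}u^\vee\lambda_X$. Let $\mcZ(u)$ be the locus where $u$ is a homomorphism. Note that $\pi u^*$ is also a homomorphism there.

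The formal scheme $\mcN$ is formally smooth of relative dimension $n-1$ \cite{RSZ2}. The irreducible components of $\mcN_\red$ are projective and fall into finitely many $U(\mbV)$-orbits \cite{RZ,RZ2}. In particular, the Berkovich generic fiber $\mcN^\an$ has no boundary. For $u\neq0$, $\mcZ(u)$ is a Cartier divisor that is flat over $\mcO_{\breve F}$ \cite[\S2]{LL}.

Let $C/\breve F$ be complete and algebraically closed, with $\val(\pi)=1$. For a $p$-divisible group $G$ over $\mcO_C$ and an element $y$ of its universal cover $\widetilde G(\mcO_C)$, let $y^\sharp$ be the image of $y$ in $G(\mcO_C)$. By \cite[Theorems A, B and \S5.1]{SW}, $G$ gives an exact sequence on the Fargues--Fontaine curve,
$$0\to V_pG\otimes\mcO\to\mcF(G)\to\Lie G\otimes C\to0,$$
with $\mcF(G)$ a vector bundle and the last term supported at infinity. It has these properties.
\begin{enumerate}[label=(S\arabic*)]
\item The functor $G\mapsto(T_pG,\mcF(G))$ is an equivalence onto the category of all such pairs, compatible with duality.
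\item We have $H^0(\mcF(G))=\widetilde G(\mcO_C)$, and the map to $\Lie G\otimes C$ is $y\mapsto\log y^\sharp$. On the fiber at infinity, this map is the projection from the Dieudonn\'e module to the Lie algebra.
\item Maps $\mcF(G)\to\mcF(G')$ are the same as quasi-homomorphisms over $\mcO_C/p$.
\end{enumerate}
We view bundles with an $F$-action as bundles on the curve for $F$. The inclusion $F\subset C$ and its conjugate define points $\infty$ and $\bar\infty$ of this curve. Identify $T_p\E$ with $\pi^{-1}\mcO_F$. Then $\mcF(\E)=\mcO(\bar\infty)$, and $\psi_F$ is a character of $\E[p^\infty]=F/\pi^{-1}\mcO_F$ that is non-trivial on $\E[\pi]$.

The non-zero points of $\E[\pi]$ have valuation $\epsilon=1/(q-1)$, and $\log$ preserves valuations $>\epsilon$. For $z\in H^0(\mcO(\bar\infty))$ with $z^\sharp$ not torsion, put
$$\kappa(z)=\psi_F(a)\big(\val(z^\sharp-a)-\epsilon\big)$$
if there is a torsion point $a$ with $\val(z^\sharp-a)>\epsilon$, and $\kappa(z)=0$ otherwise. Summing over cosets of $\E[\pi]$ shows that
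\begin{equation}\label{eqKappa}
\kappa(z)=\sum_{a\in\E[\pi^j]}\psi_F(a)\val(z^\sharp-a)\qquad\text{if $j\geq1$ and $\val((\pi^jz)^\sharp)>\epsilon$.}
\end{equation}

By a \emph{modification} we mean a pair of hermitian spaces $(V,\mbV)$ of any dimension with an isometry $V\otimes\mcO\cong\mbV\otimes\mcO$ away from $\{\infty,\bar\infty\}$, such that $V\otimes\mcO\subset\mbV\otimes\mcO$ with colength one at $\infty$. By duality, the opposite inclusion holds at $\bar\infty$. Let $\mcF$ be the sum of the two bundles. Its quotients by them give maps $\ell,\ell'\colon H^0(\mcF)\to C$ with kernels $V$ and $\mbV$, respectively. The intersection $\mbW=V\cap\mbV$ is a proper subspace of both. For $v\in V$, $u\in\mbV$ and $y\in H^0(\mcF)$, the functions $(v,y)$ and $(y,u)$ are sections of $\mcO(\bar\infty)$. Their polar parts are, for suitably normalized $\ell$ and $\ell'$,
\begin{equation}\label{eqLog}
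\log(v,y)^\sharp=\ell'(v)\ell(y),\qquad\log(y,u)^\sharp=\ell'(y)\ell(u).
\end{equation}
We write $\kappa(v,y)$ for $\kappa((v,y))$. For a lattice $\Lambda\subset V$, let $G_\Lambda$ be the one-dimensional $p$-divisible group attached to $(\Lambda,\mcF)$.

\begin{prop}\label{propKernel}
Assume that $\mbW=0$. Then $G_\Lambda$ is a formal group. There are a function $\nu\colon H^0(\mcF)\to(0,\infty]$ and a constant $c>0$ with the following properties.
\begin{enumerate}[label=(\arabic*)]
\item We have $\nu(y\pm y')\geq\min(\nu(y),\nu(y'))$. Also $\nu(by)=\deg(b)\nu(y)$ for every self-quasi-isogeny $b$ of $G_\Lambda\otimes\mcO_C/p$.
\item For Schwartz functions $\phi$ and $\alpha$, and for $y\notin V$, resp.\ $y\notin\mbV$,
$$\int_V\kappa(v,y)\phi(v)\,dv=\int_V\nu(y-v)\hat\phi(v)\,dv,\qquad\int_\mbV\kappa(y,u)\alpha(u)\,du=c\int_\mbV\nu(y-u)\hat\alpha(u)\,du.$$
\item If $\Lambda$ is self-dual, then $\Psi(u)=\int_\Lambda\kappa(v,u)\,dv$ is the valuation of $u^\sharp\in G_\Lambda(\mcO_C)$, and $\hat\Psi=\Psi$ as distributions on $\mbV$.
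\end{enumerate}
\end{prop}
\begin{proof}
An \'etale quotient of $G=G_\Lambda$ would give a non-zero map $\mcF\to\mcO$. It would have the form $(\,\cdot\,,v)$ with $v\in V$ and $\ell'(v)=0$, contradicting $\mbW=0$. So $G(\mcO_C)$ is the open unit disc, with torsion subgroup $V/\Lambda$. Let $\chi$ be a homomorphism from $G$ to a one-dimensional formal $p$-divisible group that is surjective on torsion points. Then
\begin{equation}\label{eqWeier}
\val\chi(z)=\sum_{t\in\ker\chi}\val(z-t).
\end{equation}
Indeed, $\chi$ is a power series over $\mcO_C$ whose zeros are simple and torsion. By the Newton polygon, the left side exceeds the right side by a constant $\geq0$. The left side takes arbitrarily small values, so the constant is $0$.

An isogeny of such groups over $\mcO_C/p$ multiplies all small enough valuations by its degree. So for $y\neq0$, the sequence $q^{j\dim V}\val((\pi^{-j}y)^\sharp)$ is eventually constant. Define $\nu(y)$ as its limit divided by the volume of $\Lambda$. The same remark gives (1) and shows that $\nu$ does not depend on $\Lambda$. By (S3), it also shows that the function constructed from a lattice in $\mbV$ is $c\nu$ for some $c>0$. Formula \eqref{eqWeier} for $\chi=\pi^j$ gives
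\begin{equation}\label{eqNu}
\val(y^\sharp)=\int_\Lambda\nu(y-v)\,dv.
\end{equation}

By symmetry, it is enough to prove the first identity in (2). Choose $\Lambda$ with $\operatorname{supp}\phi\subseteq\Lambda^\vee$. Choose $j\geq1$ such that $\phi$ is $\pi^j\Lambda^\vee$-invariant and $\val((\pi^jy)^\sharp)>\epsilon$. By (S1), each non-zero $v\in\Lambda^\vee$ gives a homomorphism $(v,\,\cdot\,)\colon G\to\E$. By \eqref{eqKappa} and \eqref{eqWeier},
$$\kappa(v,y)=\sum_{t\in V/\Lambda,\ (v,t)\in\E[\pi^j]}\psi_F((v,t))\val(y^\sharp-t).$$
The sum of the absolute values has only a logarithmic singularity at $v=0$, so we may integrate termwise against $\phi$. If $\pi^jt=0$, the condition on $(v,t)$ is automatic and the coefficient of $\val(y^\sharp-t)$ is $\hat\phi(t)$. If $t$ has order $\pi^i$ with $i>j$, translating $v$ by $\pi^{i-1}\Lambda^\vee$ shows that the coefficient is $0=\hat\phi(t)$. Now (2) follows from \eqref{eqNu}.

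Taking $\phi=1_\Lambda$ gives $\Psi(u)=\int_\Lambda\nu(u-v)\,dv=\val(u^\sharp)$. Integrating the second identity of (2) over $y\in\Lambda$ then gives $\Psi=c\hat\Psi$. As $\Psi$ is even and non-zero, $c^2=1$, so $c=1$.
\end{proof}

For modifications with complex multiplication, $\nu$ is the kernel of the operator $\mcK$ from Section 3.

\begin{lem}\label{lemCM}
Let $B=A\otimes F$ be a field and $\tau\colon B\to C$ an $F$-embedding. Let $\mbV$ be a hermitian line over $B$, with norm form $\xi$. The kernel of $\mbV\otimes_FC\to\mbV\otimes_{B,\tau}C$ defines a modification $(V,\mbV)$ with $\mbW=0$, where $V$ is the other hermitian line over $B$. For $0\neq u\in\mbV$ and measurable $f\geq0$ on $A$,
$$[A:F_0]\int_V\nu(u-v)f(\xi(v))\,dv=2\,\mcK f(\xi(u)).$$
\end{lem}
\begin{proof}
Work on the curve for $B$, whose Picard group is $\mathbb Z$ \cite{FF}. The modified bundle is $\mbV\otimes\mcO(\bar\infty_\tau-\infty_\tau)$. It has degree $0$, so it is trivial. The space $\mbW$ is a proper $B$-subspace, so it is zero. The line bundle $\mcF$ has a conjugate-linear automorphism $j$. It exchanges the two points, and hence $V$ and $\mbV$. By (S3), $B\oplus Bj$ acts on $G_\Lambda\otimes\mcO_C/p$ by quasi-endomorphisms, and these form a division algebra. So $j^2\in A^\times$ is not a norm. The form $(y,jy')$ is bilinear on a line bundle, hence symmetric. This gives $\xi(jv)=j^2\xi(v)$, and in particular $V\not\cong\mbV$.

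We have $\deg(b)=|b\bar b|_A^{-1}$ for $b\in B^\times$, and so $\deg(j)=|j^2|_A^{-1}$. Hence $\nu(y)|\xi(y)|_A$ takes one value $c_0$ on all non-zero $y\in V\cup\mbV$. The elements $a+bj$ and $a-bj$ are conjugate under $\pi$, so $\nu(u+v)=\nu(u-v)$. Since $p$ is odd, the ultrametric inequality now gives
$$\nu(u-v)=\min(\nu(u),\nu(v))=c_0\,|\xi(u)-\xi(v)|_A^{-1}.$$
So the formula holds up to a constant factor. To find it, take $f=1_{\mcO_A}$ and let $u\to0$. The right side is $\operatorname{ord}_\varpi\Nm\xi(u)+O(1)$. By Proposition \ref{propKernel} (2) and \eqref{eqLog}, the left side is $[A:F_0]\val\ell(u)+O(1)$, which has the same leading term.
\end{proof}

We return to $\mcN$. Let $x\in\mcN^\an$, and let $X$ be the corresponding group over some $\mcO_C$. The lattice $\Lambda_x=\Hom_{\mcO_F}(T_p\E,T_pX)$ is self-dual in $V_x=\Lambda_x[1/p]$. The framing identifies $\mcF(X)$ with $\mbV\otimes\mcO(\bar\infty)$. By the signature condition, $(V_x,\mbV)$ is a modification. We call $x$ \emph{generic} if $\mbW_x=0$, that is, if it lies on no special divisor. Gauss points of polydiscs are generic, so generic points are dense. Let $L_x(u)$ be the valuation at $x$ of a local equation of $\mcZ(u)$, and put $\Psi_x(u)=\int_{\Lambda_x}\kappa(v,u)\,dv$.

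\begin{thm}\label{thmMod}
For every $x\in\mcN^\an$, we have $L_x+\hat L_x=\Psi_x$ as distributions on $\mbV$.
\end{thm}
\noindent\emph{Proof.} Put $H_x=L_x+\hat L_x-\Psi_x$. We first describe how the terms vary over an affinoid domain $Y\subset\mcN^\an$.

We have $L_x(u+u')\geq\min(L_x(u),L_x(u'))$. For each $N$, there is a lattice on which $L_x\geq N$ for all $x\in Y$, cf.\ \cite[Lemma 4.4]{M}. So $L\colon Y\times\mbV\to[0,\infty]$ is continuous. It has compact support, and $L_x(u)=\infty$ exactly if $u\in\Lambda_x$. By Grothendieck--Messing theory and (S2), the obstruction to lifting $u$ from $\mcO_C/p$ is $\ell_x(u)$ times an element independent of $u$. So
\begin{equation}\label{eqGM}
L_x(u)=\val\ell_x(u)+c_x\qquad\text{whenever }L_x(u)\geq\val(p).
\end{equation}

Let $Y_\infty$ be the compact inverse limit of the finite \'etale covers of $Y$ that trivialize the torsion of $X$ and $\E$. Over it, $\Lambda_x$ is a fixed lattice $\Lambda$. The function $z(v,u)=(v,u)^\sharp$ on $Y_\infty$ is obtained by applying $u^*$ to a sequence of torsion points of $X$. By the limit formula in \cite[Proposition 3.1.3]{SW}, it is a uniform limit of analytic functions at finite level, over each member of a finite affinoid cover of $Y$. It is bi-additive for the group law, and continuous in $(v,u)$ for the supremum norm. Near $x_0\in Y_\infty$ we may take $\ell_x(u)=\log z(v_1,u)$ for a fixed $v_1\notin\mbW_{x_0}$. If $v_0$ or $u_0$ lies in $\mbW_{x_0}$, then $(v_0,u_0)\in F$ at $x_0$. For $(x,v,u)$ near $(x_0,v_0,u_0)$, we then get from \eqref{eqLog}
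\begin{equation}\label{eqLocal}
\kappa(v,u)=\psi_F((v_0,u_0))\big(\val\ell'_x(v)+\val\ell_x(u)-\epsilon\big).
\end{equation}
By \eqref{eqGM} and \eqref{eqLocal}, all singularities are valuations of non-zero linear forms that vary continuously in a compact family. These are uniformly integrable. So $x\mapsto\int H_x\alpha$ is continuous for every Schwartz function $\alpha$.

\begin{lem}\label{lemSchwartz}
There is a lattice $\mbL\subset\mbV$ such that for all $x\in Y$, $H_x$ is an $\mbL$-invariant function with support in $\mbL^\vee$.
\end{lem}
\begin{proof}
By continuity we may restrict to generic $x$. Then $\hat H_x=H_x$ by Proposition \ref{propKernel} (3), so it is enough to prove the invariance. It holds for $\hat L_x$, since $L$ has compact support. It remains to treat $\Psi_x-L_x$.

We claim that $\Psi_x\leq1$ outside a compact set independent of $x$. If $\Psi_x(u)=\val(u^\sharp)>1$, then $\val z(v,u')>1$ for all $v\in\Lambda$ and $u'\in\mathbb Z_pu$. Suppose such $u$ were unbounded. Rescaling and passing to a limit, we would find $x\in Y_\infty$ and $u\neq0$ with $\val z(v,p^{-j}u)\geq1$ for all $v\in\Lambda$ and all $j$. This forces $(v,u)=0$ for all $v$, which is impossible. On the other hand, $\Psi_x>1$ on a fixed small lattice. By the ultrametric inequality, $\Psi_x$ is invariant under this lattice outside the compact set.

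By compactness, it is left to show that $\Psi_x(u)-L_x(u)$ is independent of $u$ for $(x,u)$ near any given $(x_0,u_0)\in Y_\infty\times\mbV$. If $u_0\notin\mbW_{x_0}$, then $\val\ell_x(u)$ is independent of $u$ there, and so are $\kappa(v,u)$ and $L_x(u)$. If $u_0\in\mbW_{x_0}$, then integrating \eqref{eqLocal} over $v$ shows that $\Psi_x(u)-1_\Lambda(u_0)\val\ell_x(u)$ is independent of $u$. By \eqref{eqGM}, the same holds with $L_x$ in place of $\Psi_x$.
\end{proof}

Call a function \emph{pluriharmonic} at $x_0\in\mcN^\an$ if it is a linear combination of functions $\val f$ near some point above $x_0$ in a finite \'etale cover of a neighborhood. Here $f$ may be a family of invertible analytic functions $f_i$ on a finite affinoid cover, with $|f_i/f_j-1|<1$ on overlaps. Such a family defines a Cartier divisor on a formal model, whose line bundle is trivial on the reduced special fiber. In particular, pluriharmonic functions restrict to harmonic functions on discs.

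\begin{lem}\label{lemHarm}
If $\alpha$ and $\hat\alpha$ vanish on $\mbW_{x_0}$, then $x\mapsto\int\Psi_x\alpha$ is pluriharmonic at $x_0$. Moreover, near $x_0$ the integral $\int L_x(\alpha+\hat\alpha)$ equals a finite Riemann sum $\sum a_jL_x(u_j)$ with $u_j\notin\mbW_{x_0}$.
\end{lem}
\begin{proof}
Lift $x_0$ to $Y_\infty$ and divide $\Lambda$ into small balls. Consider a ball around $v_0\notin\mbW_{x_0}$. For $u\in\operatorname{supp}\alpha$, the point $z(v_0,u)$ is not torsion at $x_0$. By \eqref{eqKappa}, the ball contributes a finite combination of functions $\val(z(v_0,u_j)-a)$. For a ball around $v_0\in\mbW_{x_0}$, use \eqref{eqLocal}. After integration in $u$, the term $\val\ell'_x(v)$ has coefficient $\hat\alpha(v_0)=0$. A finite combination of functions $\val\ell_x(u_j)$ remains. In both cases we have valuations of functions that are non-zero at $x_0$, and we may replace these functions by approximations at finite level. The last claim holds because $L_x(u)$ is locally independent of $u$ near points where it is finite.
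\end{proof}

Let $U\subset\mcN^\an$ be the open polydisc of points that specialize to a given closed point of $\mcN$. On $U$ we have $L_x(u)=\val f_u(x)$ for a power series $f_u$ over $\mcO_{\breve F}$. We claim that $H_x$ does not depend on $x\in U$.

Fix $x_0\in U$ and $u_0\in\mbV$, and take $\mbL$ as in Lemma \ref{lemSchwartz} for a neighborhood of $x_0$. Choose a hyperplane $e^\perp\supseteq\mbW_{x_0}$. Let $\alpha_0$ be the characteristic function of a small ball in $u_0+\mbL$ that misses $e^\perp$, scaled to have integral $1$. Put $\alpha=\alpha_0-\alpha_0(\,\cdot-ae)$ with $a\in F$ large. Then $\alpha$ and $\hat\alpha$ vanish on $e^\perp$, and near $x_0$
$$H_x(u_0)=\int H_x\alpha=\int L_x(\alpha+\hat\alpha)-\int\Psi_x\alpha.$$
By Lemma \ref{lemHarm}, $H_x(u_0)$ is pluriharmonic on $U$. A harmonic function on an open disc is constant \cite[Chapter 7]{BR}. Any two classical points of $U$ lie on a disc, and they are dense. This proves the claim.

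Now let $x_j\in U$ be the Gauss points of polydiscs whose radii increase to $1$. Since $\mcZ(u)$ is flat, $\pi\nmid f_u$, so $L_{x_j}(u)$ decreases to $0$ for $u\neq0$. By dominated convergence, $\hat L_{x_j}\to0$ as well. Hence $\Psi_{x_j}$ converges on $\mbV\setminus\{0\}$ to the bounded function $\Psi=-H_{x_1}$. By Proposition \ref{propKernel} (3), each $\Psi_{x_j}$ is a valuation on a formal group. So $\Psi\geq0$ and
$$\Psi(pu)\geq\min\big(\Psi(u)+\val(p),\ 2\Psi(u)\big).$$
A bounded function with these properties is zero. Thus $H_x=0$ at all classical points, and everywhere by continuity.\qed

\begin{cor}\label{corVert}
Let $\mcC\subseteq\mcN_\red$ be a proper integral curve. Then $c(u)=\deg\mcO(\mcZ(u))|_\mcC$ extends to a Schwartz function on $\mbV$, and $\hat c=-c$.
\end{cor}
\begin{proof}
The order of vanishing along $\mcC$ is a valuation. It defines a generic point $y\in\mcN^\an$ that specializes to the generic point of $\mcC$. We claim that $\sum a_jc(u_j)=0$ whenever $\sum a_jL_x(u_j)$ is pluriharmonic at $y$.

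Take a compact neighborhood of a point $y'$ above $y$ on which $\sum a_jL_x(u_j)=\sum b_i\val f_i$. On a suitable normal formal model that maps to $\mcN$, this is an equality $\sum a_j\mcZ(u_j)=\sum b_i\operatorname{div}f_i$. Since $y'$ is an interior point, the closure of its specialization is proper \cite{Te}. This closure dominates $\mcC$, so it contains a proper curve that is finite over $\mcC$. Taking degrees on that curve proves the claim.

It follows that $c$ is locally constant on $\mbV\setminus\{0\}$, and by \eqref{eqGM} it is constant near $0$. It vanishes for large $u$, since then $\mcZ(u)\cap\mcC=\emptyset$. By Theorem \ref{thmMod} and Lemma \ref{lemHarm}, $\int(c+\hat c)\alpha=0$ whenever $\alpha(0)=\hat\alpha(0)=0$. So the Schwartz function $c+\hat c$ is a combination of $1$ and the Dirac distribution, and hence zero.
\end{proof}

\section{Intersection numbers on fixed loci}
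We now finish the proof of Theorem \ref{thmAFL}. Let $\Fix(g)\subseteq\mcN$ be the fixed locus of $g\in U(\mbV)$.

\begin{lem}\label{lemIntShift}
Let $(g,u)$ be regular semi-simple. The intersection $\Fix(g)\cap\mcZ(u)$ is empty unless the invariant is integral. A shift changes neither this intersection nor the complex that defines $\Int(g,u)$.
\end{lem}
\begin{proof}
At a point of the intersection, $g$ is an automorphism of $X$ and all $\pi u^*g^iu$ are endomorphisms of $\E$. This gives integrality. Over $\mcZ(u)$, the element $r=1+\lambda'u\circ\pi u^*$ of Lemma \ref{lemShift} and its inverse are endomorphisms of $X$. So $r$ is the identity on $\mcZ(u)$. The complex in question is $\mcO_\Delta\otimes^{\mbL}(\mathrm{id},g)_*\mcO_{\mcZ(u)}$, which depends only on $g|_{\mcZ(u)}$.
\end{proof}

In view of Lemma \ref{lemShift}, we assume from now on that $P$ is separable. Write $\mbV=\mbV_i\oplus\mbV^i$, where $\mbV_i=B_i\mbV$.

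\begin{lem}\label{lemFix}
The formal scheme $\Fix(g)$ is the $\pi$-adic completion of a scheme locally of finite type over $\mcO_{\breve F}$ with \'etale generic fiber. Its $\mcO_C$-points correspond to the triples $(i,\tau,\Lambda)$, where $B_i$ is a field, $\tau\colon B_i\to C$ is an $F$-embedding, and $\Lambda$ is a $g$-stable self-dual lattice in $V_i\oplus\mbV^i$. Here $V_i$ is as in Lemma \ref{lemCM}.
\end{lem}
\begin{proof}
Points of $\mcN(\mcO_C)$ are modifications $(V,\mbV)$ together with a self-dual lattice in $V$. The period map to the space of hyperplanes in $\mbV\otimes_FC$ is \'etale \cite[\S5]{RZ}, \cite[\S6]{SW}. The $g$-stable hyperplanes are reduced points and correspond to the $F$-algebra maps $\tau\colon B\to C$. If $\tau$ factors through a split $B_i$, the modified bundle has a direct summand of non-zero degree, so it is not trivial. Otherwise Lemma \ref{lemCM} applies. This describes the generic fiber.

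Consider a map $\Spf\bar k[[t]]\to\Fix(g)$. Up to isogeny, $X$ is then a product of groups with complex multiplication by a field, and each of these is isoclinic in both fibers. So $X$ is isoclinic. By \cite{OZ} it is isogenous to a constant group. The framing is therefore defined over $\Spec\bar k[[t]]$, and the map factors through $\mcN_\red$. It follows that the affine rings of $\Fix(g)$ are $\pi$-adic. Each is an extension of a finite flat $\mcO_{\breve F}$-algebra by an ideal killed by a power of $\pi$, and so is of finite type.
\end{proof}

For regular semi-simple $(g,u)$, the intersection $\Fix(g)\cap\mcZ(u)$ has empty generic fiber, because $u\notin\mbV^i$. It is quasi-compact, because its Dieudonn\'e lattices are bounded in terms of $Ru$ and its dual. So it is a proper scheme, and $\Int(g,u)$ is defined.

\begin{prop}\label{propGeo}
The function $\Int(g,\cdot)$ is locally constant and square-integrable in $\xi$, and
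$$\Int+\widehat{\Int}=2\,\mcK\Cnt.$$
\end{prop}
\begin{proof}
The conjugacy class of $g$ is closed, and $U(\mbV)$ acts properly on $\mcN_\red$ with finitely many orbits of components. So $\Fix(g)$ is quasi-compact modulo the centralizer of $g$. Choose a discrete cocompact subgroup $\Gamma$ of this torus, small enough that the quotient by $\Gamma$ of the scheme in Lemma \ref{lemFix} is a scheme of finite type.

Consider the class of $\mcO_\Delta\otimes^{\mbL}\mcO_{(\mathrm{id}\times g)\Delta}$ in the Grothendieck group of coherent sheaves on this quotient. By the spectral sequence of the filtered Koszul complex \cite[IV.A]{Se}, it is the restriction to the zero section of the structure sheaf of the normal cone of $\Fix(g)$ in $\mcN$. This cone has dimension at most $n$ and lies in a vector bundle of rank $n-1$. Pullback to a vector bundle is surjective on Chow groups \cite[Proposition 1.9 and \S20.1]{Fu}. By induction on the dimension, the class is a combination of structure sheaves of integral curves and points.

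Points have intersection number $0$ with $\mcZ(u)$. Horizontal curves occur with multiplicity one, since the generic fiber is \'etale. We obtain
$$\Int(g,u)=\sum_{x\in\Fix(g)(\mcO_C)}L_x(u)+\sum_{\mcC}m_\mcC\deg\mcO(\mcZ(u))|_\mcC,$$
where the $\mcC$ are proper vertical curves and the $m_\mcC$ do not depend on $u$. Both sums run over finitely many $\Gamma$-orbits. The terms have compact support and at most logarithmic singularities along $u_i=0$. So the sum is locally constant for $\xi\in A^\times$, has bounded support in $\xi$, and is absolutely $O\big(\prod_i(1+\big|\log|\xi_i|_i\big|)\big)$. We may therefore take the Fourier transform termwise. Theorem \ref{thmMod} and Corollary \ref{corVert} give
$$\Int+\widehat{\Int}=\sum_x\Psi_x.$$

At $x=(i,\tau,\Lambda)$, we have $\kappa(v,u)=\kappa(v_i,u_i)\psi_F((v^i,u^i))$. Proposition \ref{propKernel} (2) for $(V_i,\mbV_i)$ and the identity $\hat1_\Lambda=1_\Lambda$ give
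$$\Psi_x(u)=\int_{V_i}\nu(u_i-v_i)\,1_\Lambda(v_i+u^i)\,dv_i.$$
Summing over $\Lambda$ turns $1_\Lambda$ into $\Cnt$. There are $[A_i:F_0]$ embeddings $\tau$, so by Lemma \ref{lemCM} the factor $B_i$ contributes $2\mcK_i\Cnt$. For split $B_i$ we have $\mcK_i=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmAFL}]
Part (1) is in Proposition \ref{propAn}. For (2), put $D=2\Orb'(0)+\log q\cdot\Int$ on non-split invariants and $D=0$ on split ones. Integral invariants with $Q(t)\in R^\times$ are split. So Lemmas \ref{lemOrb} and \ref{lemIntShift} give (D1) and (D2). By (W2), Proposition \ref{propGeo} says that $(w-1)\Int=-2\mcK\Cnt$. Together with Proposition \ref{propAn}, this gives (D3). Theorem \ref{thmVan} shows that $D=0$.
\end{proof}

\section{Application to arithmetic transfer}\label{sectAT}
We now allow any $n\geq2$ and prove Theorem \ref{thmAT}. Paragraphs (1)--(3) recall the setting of \cite{RSZ1,RSZ2}.

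(1) Let $W_0$ and $W_1$ be the split and non-split hermitian spaces of dimension $n$, each with a special vector $u_0$ of norm $(-1)^{n-1}$. Let $e$ be the last standard basis vector of $F_0^n$ and $e^*$ its transpose. Elements $\gamma\in S_n$ and $g\in U(W_i)$ match if they are $\GL_{n-1}(F)$-conjugate, in a basis of $u_0^\perp$ followed by $u_0$. Put
$$\Orb(\gamma,f,s)=\int_{\GL_{n-1}(F_0)}f(h^{-1}\gamma h)\,\eta(\det h)\,|\det h|^s\,dh,$$
and let $\partial\!\Orb$ be its derivative at $s=0$. The transfer factor $\omega(\gamma)$ is $\tilde\eta(\Omega(\gamma,e))$ times a locally constant function of $\det\gamma$. We absorb this function into $f$. That $f$ has transfer $(f_0,0)$ means that $\omega(\gamma)\Orb(\gamma,f,0)$ equals $\Orb(g,f_0)=\int_{U(u_0^\perp)}f_0(h^{-1}gh)\,dh$ for $i=0$, and vanishes for $i=1$.

(2) The $\pi$-modular lattices are $\pi$ times the self-dual ones. For odd $n$, let $\Lambda^\flat\subset u_0^\perp$ be $\pi$-modular, and let $f_0$ be the characteristic function of the stabilizer of $\Lambda^\flat\oplus\mcO_Fu_0$. For even $n$, let $\Lambda^\flat$ be almost $\pi$-modular. Then $\Lambda^\flat\oplus\mcO_Fu_0$ contains two $\pi$-modular lattices, with stabilizers $K^\pm$, and $f_0=1_{K^\flat K^+}+1_{K^\flat K^-}$. In both cases, the stabilizer $K^\flat$ of $\Lambda^\flat$ has volume $1$.

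For even $n$, the map $\Lambda\mapsto\pi\Lambda+\mcO_Fu_0$ is two-to-one from the self-dual lattices containing $u_0$ onto the $U(u_0^\perp)$-orbit of $\Lambda^\flat\oplus\mcO_Fu_0$. A unitary element that stabilizes an image lattice fixes or exchanges its two preimages according as its determinant is $1$ or $-1$ modulo $\pi$.

(3) For odd $n$, there is an embedding $\delta\colon\mcN_{n-1}\to\mcN_n$ given by $Y\mapsto Y\times\E$. For even $n$, there are two embeddings $\delta^\pm$. They send $Y$ to the two $\pi$-modular groups with an isogeny of degree $q$ to $Y\times\E$. In both cases, $\Int(g)$ is the intersection number in $\mcN_{n-1}\times\mcN_n$ of the union of the graphs with its translate by $1\times g$.

Let $n$ be even. Our form on $\mbV$ is $-\varpi^{-1}$ times that of \cite{RSZ2}, so multiplication by $\pi$ identifies $W_1$ with $\mbV$. By a theorem of Yao \cite[Theorem 5.5]{Y}, $\delta^+\sqcup\delta^-$ is then an isomorphism onto $\mcZ(u_0)$. The reflection $g_0$ in $u_0$ exchanges $\delta^+$ and $\delta^-$. For $g^\flat\in U(u_0^\perp)$, we have $(g^\flat\oplus1)\delta^+=\delta^\pm g^\flat$ according as $\det g^\flat\equiv\pm1$.

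(4) \emph{Proof of Theorem \ref{thmAT} for even $n$.} Let $\Delta^\pm$ be the graph of $\delta^\pm$. Restricting to $\mcZ(u_0)\times\mcN_n$ gives $\Int(g,u_0)=\Delta^+\cdot g\Delta^++\Delta^-\cdot g\Delta^-$. The two mixed terms add up to $\Int(gg_0,u_0)$. Together with (2), this gives
$$\Int(g)=\Int(g,u_0)+\Int(gg_0,u_0),\qquad\Orb(g,f_0)=\Cnt(g,u_0)+\Cnt(gg_0,u_0).$$
If $\gamma$ matches $g$, then $(\gamma,e,-e^*)$ matches $(g,u_0)$. The group $\GL_n(\mcO_{F_0})$ acts transitively on the integral pairs $(v,v^*)$ with $v^*v=-1$. So a constant multiple $f_1$ of
$$\gamma\mapsto\int_{\GL_n(\mcO_{F_0})}f'(h^{-1}\gamma h,h^{-1}e,-e^*h)\,\eta(\det h)\,dh$$
satisfies
\begin{equation}\label{eqDesc}
\Orb(\gamma,e,-e^*;s)=c(\gamma)^s\,\omega(\gamma)\Orb(\gamma,f_1,s)
\end{equation}
for some $c(\gamma)>0$. Put $J=\operatorname{diag}(1,\dots,1,\pi)$. The map $\gamma\mapsto J\gamma\bar J^{-1}$ is a $\GL_{n-1}(F_0)$-equivariant automorphism of $S_n$. It corresponds to $g\mapsto gg_0$, and it multiplies $\omega$ by a constant $\zeta$. Put $f(\gamma)=f_1(\gamma)+\zeta f_1(J\gamma\bar J^{-1})$. By Theorem \ref{thmAFL} (1), $f$ has transfer $(f_0,0)$, and \eqref{eqDesc} vanishes at $s=0$ for $g\in U(W_1)$. So $c(\gamma)^s$ does not affect the derivative, and Theorem \ref{thmAFL} (2) gives the identity.\qed

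(5) \emph{Proof of Theorem \ref{thmAT} for odd $n$.} We apply Theorem \ref{thmAFL} to $W_i\oplus Fu_1$, where $u_1$ has norm $-1$. The composite $\delta^+\delta\colon\mcN_{n-1}\to\mcN_{n+1}$ sends $Y$ to $Y\times(\Pi\otimes\E)$. Here $\Pi$ is one of the two self-dual lattices in $Fu_0\oplus Fu_1$ that contain $u_0$ and $u_1$. Its image is the locus $\mcZ(\Pi)$ where all elements of $\Pi$ are homomorphisms. Indeed, the factor $\Pi\otimes\E$ splits off over that locus, and the complement inherits the conditions on the Lie algebra.

Choose $r\in U(\Pi)$ such that $u_1,r^{-1}u_1$ is a basis of $\Pi$. This is possible because $U(\Pi)$ surjects onto $\SL_2(k)$. Extend $r$ by the identity and put $g'=(g\oplus1)r$. We claim that
\begin{equation}\label{eqOdd}
\Int(g)=\sum_\pm\Int((\pm g)',u_1),\qquad\Orb(g,f_0)=\sum_\pm\Cnt((\pm g)',u_1).
\end{equation}
A self-dual lattice counted by $\Cnt(g',u_1)$ contains $g'^{-1}u_1=r^{-1}u_1$, and so has $\Pi$ as a summand. Such a lattice is $g'$-stable if and only if it is $(g\oplus1)$-stable. Exactly one of $\pm g$ has determinant $1$ modulo $\pi$, so (2) gives the second identity.

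For the first, put $\mcZ=\mcZ(u_1)$. The number $\Int(g',u_1)$ is the intersection number in $\mcZ\times\mcN_{n+1}$ of the diagonal of $\mcZ$ with the graph of $g'|_\mcZ$. We may first restrict this graph to $\mcZ\times\mcZ$. The result is the graph of $g'$ over $\mcZ(u_1)\cap\mcZ(r^{-1}u_1)=\mcZ(\Pi)$. There are no higher Tor-terms, because $\mcZ(\Pi)$ has codimension two. Moreover, $r$ acts trivially on $\mcZ(\Pi)$. By (3) and the projection formula, $\Int(g',u_1)$ equals $\Int(g)$ if $\det g\equiv1$, and $0$ otherwise. As $-1$ acts trivially on $\mcN_n$, this proves \eqref{eqOdd}.

It remains to prove the analog of \eqref{eqDesc}. Let $r'\in S_2$ match $r$, and let it act on the last two coordinates of $F^{n+1}$. For $\gamma\in S_n$, put
$$\gamma'=(\gamma\oplus1)r',\qquad\sigma_\gamma=(\gamma\oplus1)\sigma,\qquad v=e_{n+1},\qquad v^*=-e_{n+1}^*.$$
The involution $\sigma_\gamma$ inverts $\gamma'$ and fixes $v$ and $v^*$. If $\gamma$ matches $g$, this datum has the invariant of $(g',u_1)$, and we evaluate \eqref{eqLat} on it. A triangular change of basis shows that $\Omega(\gamma',v)$ is a non-zero constant times $\det\gamma\cdot\Omega(\gamma,e)$. In particular, the datum is regular semi-simple.

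As above, every lattice in \eqref{eqLat} has the form $M=M^\flat\oplus\Pi'$, where $\Pi'$ is spanned by $v$ and $r'^{-1}v$. It is stable under $\sigma_\gamma\gamma'=\sigma r'$, so $M^\flat$ is $\sigma$-stable. This involution exchanges the two summands of $\overline M=\overline M^+\oplus\gamma'^{-1}\overline M^+$, and it exchanges $v$ and $r'^{-1}v$. So the two eigenspaces of $\sigma$ on $M^\flat/\pi M^\flat$ have equal dimension. Hence all $M^\flat$ lie in a single $\GL_{n-1}(F_0)$-orbit.

Fix one $M^\flat$ in this orbit. The $\gamma$ for which $M^\flat\oplus\Pi'$ is admissible form a compact open set. On it, $\tilde\eta(\Omega_M)/\omega(\gamma)$ is locally constant and $|\Omega_M/\Omega(\gamma,e)|$ is constant. Let $f_1$ be the first of these functions, extended by zero and divided by the volume of the stabilizer of $M^\flat$. Then \eqref{eqLat} equals $c(\gamma)^s\omega(\gamma)\Orb(\gamma,f_1,s)$ with $c(\gamma)>0$. The ratio $\zeta=\omega(-\gamma)/\omega(\gamma)$ is constant. By \eqref{eqOdd} and Theorem \ref{thmAFL}, the function $f(\gamma)=f_1(\gamma)+\zeta f_1(-\gamma)$ has the required properties.\qed

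\end{document}
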